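\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Propagation of smallness and controllability]
{Propagation of smallness and controllability from measurable sets for Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations with controls acting on sets that may have no interior point. Local exact controllability to non-analytic trajectories is proved from every set of positive measure, and from every Borel set of Hausdorff dimension greater than $n-1$. It rests on a H\"older type propagation of smallness for parabolic-elliptic systems with bounded time-dependent lower order coefficients, in which the threshold $n-1$ is sharp. As a consequence, heat equations with bounded time-dependent potentials and drifts are observable from the same sets.
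\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the controllability of the Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_t y-\triangle y+\dv(y\otimes y)+\nabla p=f+v\mu,\quad \dv y=0 &\mbox{in } \Omega\times(0,T),\\
y=0 &\mbox{on } \partial\Omega\times(0,T),
\end{array}\right.
\end{equation}
where $\Omega\subset\mathbb R^n$ is a bounded, connected, smooth domain and $n=2,3$. The force $f\in L^2(0,T;H^{-1}(\Omega))$ is given, $v$ is the control, and the measure $\mu$ describes where it acts. The classical choice is $\mu=1_\omega\,dx$. Let $H$ and $V$ be the closures of the solenoidal test fields in $L^2$ and $H^1$. The target is a weak solution $\bar y\in C([0,T];H)\cap L^2(0,T;V)$ of (\ref{NS}) with $v=0$, such that
\begin{equation}\label{ybar}
\bar y\in L^\infty(\Omega\times(0,T)),\qquad \partial_t\bar y\in L^2(\Omega\times(0,T)).
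\end{equation}
For open sets $\omega$, local exact controllability to trajectories was proved by Imanuvilov \cite{I} and by Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP}. Their Carleman estimates use the openness of $\omega$ in an essential way.

The results for measurable sets $\omega$ follow two lines. The first relies on analyticity. It was developed for parabolic equations by Apraiz and Escauriaza \cite{AE}, Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}, and Escauriaza, Montaner and Zhang \cite{EMZ}. Chaves-Silva, Souza and Zhang \cite{CSZ} treated the Stokes system in this way. For the constant coefficient heat equation, Green, Le Balc'h, Martin and Orsoni \cite{GLMO} reached all sets of dimension greater than $n-1$. The second line passes, through sums of eigenfunctions, to the elliptic propagation of smallness of Logunov and Malinnikova \cite{LM}. It allows rough coefficients but requires them to be independent of time, see Burq and Moyano \cite{BM} and Le Balc'h and Martin \cite{LBM}. Phung and Wang \cite{PW} allowed time-dependent coefficients and measurable sets of times, with $\omega$ open.

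The linearization of (\ref{NS}) at $\bar y$ has coefficients that are neither analytic nor independent of time. To our knowledge, controllability from a set of positive measure has been open in this situation, and so has the same question for the heat equation with a bounded potential $a(x,t)$ in dimensions $n\ge2$. We answer both. Assume that $\mu$ is a nonzero positive Borel measure with compact support in the domain, and that for some $s>n-1$
\begin{equation}\label{frost}
\mu(\mathbb B_r(x))\le r^s\qquad\mbox{for all } x\in\mathbb R^n,\ r>0.
\end{equation}

\begin{theorem}\label{th1}
Let $n=2,3$, and let $\bar y$ and $\mu$ satisfy (\ref{ybar}) and (\ref{frost}). There exist $\epsilon, C>0$ with the following property. If $y_0\in H$ and $\|y_0-\bar y(0)\|_{L^4(\Omega)}\le\epsilon$, then there are a control $v$ with
$$\|v\|_{L^\infty(\mu\times dt)}\le C\|y_0-\bar y(0)\|_{L^4(\Omega)}$$
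and a weak solution $y$ of (\ref{NS}), with $y-\bar y\in C([0,T];L^4)\cap L^2(0,T;V)$, such that
$$y(0)=y_0,\qquad y(T)=\bar y(T).$$
\end{theorem}

If $\omega\subset\Omega$ has positive Lebesgue measure, we may take for $\mu$ a multiple of Lebesgue measure on a compact subset of $\omega$. The control force is then a bounded function supported in $\omega$. By Frostman's lemma \cite{Ma}, every Borel set of Hausdorff dimension greater than $n-1$ also carries an admissible $\mu$.

Theorem \ref{th1} is deduced from an observability inequality for the adjoint system
\begin{equation}\label{adj}
-\partial_t\varphi-\triangle\varphi-(\nabla\varphi+\nabla\varphi^\intercal)\bar y+\nabla\pi=0,\qquad \dv\varphi=0,\qquad \varphi|_{\partial\Omega}=0.
\end{equation}
Functions in $H^1$ have traces in $L^2(\mu)$, see (\ref{trace}), and integrals against $\mu$ are understood in this sense.

\begin{theorem}\label{th2}
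Under the assumptions of Theorem \ref{th1}, there exists $C$ such that, for every interval $(t_1,t_2)\subset(0,T)$ of length $\ell\le1$, the solutions $\varphi\in C([t_1,t_2];H)\cap L^2(t_1,t_2;V)$ of (\ref{adj}) satisfy
$$\|\varphi(t_1)\|_{L^2(\Omega)}\le e^{C/\ell^4}\int_{t_1}^{t_2}\!\!\int|\varphi|\,d\mu\,dt.$$
\end{theorem}

The main work is a local estimate, valid in every dimension. We consider vector functions $u$ for which there are tensors $w$ and $F$ with
\begin{equation}\label{system}
\left\{\begin{array}{ll}
\triangle u=\dv w, & |w|\le M|\nabla u|,\\
\partial_t w-\triangle w=\dv F,\quad & |F|\le M(|u|+|\nabla u|)
\end{array}\right.
\end{equation}
in the sense of distributions. Suppose that $|h|\le C(|u|+|\nabla u|)$. If $\partial_tu-\triangle u+\nabla p=h$ and $\dv u=0$, then (\ref{system}) holds with the vorticity $w_{ij}=\partial_ju_i-\partial_iu_j$. If $\partial_tu-\triangle u=h$, it holds with $w=\nabla u$.

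\begin{theorem}\label{th3}
Let $D\subset\mathbb R^n$, $n\ge2$, be a bounded connected open set and $D'\Subset D$. Let $\mu$ have compact support in $D$ and satisfy (\ref{frost}). There exist $C>0$ and $\alpha\in(0,1)$ such that, for every $0<T\le1$ and every solution $u\in L^2(0,T;H^1(D))$ of (\ref{system}) in $D\times(0,T)$,
$$\|u\|_{L^2(D'\times(\frac T4,\frac{3T}4))}\le e^{C/T^4}\Big(\int_0^T\!\!\int|u|^2\,d\mu\,dt\Big)^{\frac\alpha2}\|u\|_{L^2(0,T;H^1(D))}^{1-\alpha}.$$
The constants do not depend on $T$ or $u$. They depend on $\mu$ only through $s$, $\mu(D)$ and the distance from $\supp\mu$ to $\partial D$.
\end{theorem}

The same theorem gives the result for heat equations.

\begin{corollary}\label{cor1}
Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded, connected, smooth domain. Let $a$ and $B$ be bounded in $\Omega\times(0,1)$, and let $\mu$ satisfy (\ref{frost}). There exists $C$ such that the weak solutions of
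$$\partial_tu-\triangle u+B(x,t)\cdot\nabla u+a(x,t)u=0,\qquad u|_{\partial\Omega}=0,$$
satisfy
$$\|u(T)\|_{L^2(\Omega)}\le e^{C/T^4}\int_0^T\!\!\int|u|\,d\mu\,dt\qquad\mbox{for } 0<T\le1.$$
\end{corollary}

Theorems \ref{th2} and \ref{th3} and Corollary \ref{cor1} fail for $s=n-1$. Let $\psi$ be the second radial Dirichlet eigenfunction of the unit ball of $\mathbb R^{n+2}$, with eigenvalue $\lambda$. In the unit ball of $\mathbb R^n$, the field $e^{-\lambda t}\psi(|x|)(-x_2,x_1,0,\dots,0)$ solves both the Stokes system and the heat equation. It vanishes on the boundary and on an interior sphere for all $t$.

Our starting point is Zhu's work on bi-Laplace equations \cite{Z}, continued in \cite{Z2}. There the equation is split into two second order equations, a Carleman estimate is applied twice, and Logunov's combinatorial argument \cite{Lo} is run on the doubling index of the system. We use this scheme for (\ref{system}), a splitting of $(\partial_t-\triangle)\triangle$. The passage from a count of bad cubes to propagation of smallness follows \cite{LM}, and the compactness argument for bounded index goes back to Han, Hardt and Lin \cite{HHL}. Carleman estimates for non-stationary Stokes systems are due to Fabre and Lebeau \cite{FL}. For three-cylinder inequalities with a cut-off in time, see Escauriaza and Vessella \cite{EV} and, for Stokes systems, Lin and Wang \cite{LW}.

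The new point is to subdivide in space only. We multiply $u$ by one fixed cut-off in time and regard the product as a function of $x$ with values in $L^2(\mathbb R)$. The error created by the cut-off is built into the doubling index, and this part of the index contracts under subdivision.

The rest of the article is arranged as follows. Section 2 introduces the doubling index and its almost monotonicity. Section 3 contains the combinatorial argument and the proof of Theorem \ref{th3}. The three-cylinder inequality stated in Section 2 is proved in Section 4. Section 5 gives the proofs of Theorem \ref{th2}, Corollary \ref{cor1} and Theorem \ref{th1}. The Appendix treats cubes of bounded index. Constants $c$, $C$, $C_i$ are positive and independent of the solution and of the length of the time interval under consideration. The symbol $\|\cdot\|$ stands for the $L^2$ norm in space and time.

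\section{Doubling index of parabolic-elliptic systems and its applications}

We first record a trace inequality. Since $s>n-1$, (\ref{frost}) implies
\begin{equation}\label{pot}
\sup_y\int_{\mathbb B_R}|x-y|^{1-n}\,d\mu(x)\le C(n,s,R).
\end{equation}
Together with $|g(x)|\le C\int|\nabla g(y)||x-y|^{1-n}dy$, this gives
\begin{equation}\label{trace}
\int|g|\,d\mu\le C(n,s,R)\int|\nabla g|\,dx\qquad\mbox{for } g\in C^1_0(\mathbb B_R).
\end{equation}
Applied to squares, (\ref{trace}) shows that restriction extends to a bounded map from $H_0^1(\mathbb B_R)$ to $L^2(\mu)$.

In Sections 2--4 and the Appendix, $u$ is as in Theorem \ref{th3} and $\|u\|_{L^2(0,T;H^1(D))}=1$. Let
$$\chi(t)=\exp\Big(-\Big[\frac{T^2}{t(T-t)}\Big]^4\Big)\quad\mbox{for } 0<t<T,$$
and $\chi=0$ elsewhere. With $\xi=-\log\chi$ we have $|\chi'|\le4T^{-1}\xi^{5/4}e^{-\xi}$. Considering the cases $\xi\le A$ and $\xi>A$, we find
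\begin{equation}\label{chi}
|\chi'|\le4T^{-1}A^{5/4}(\chi+e^{-A})\qquad\mbox{for every } A\ge2.
\end{equation}
Extend $u$ and $w$ by zero in time and set $U=\chi u$. For $\mathbb B_r(x)\subset D$ and $r\le1$, define
$$E(x,r)^2=\int_{\mathbb R}\int_{\mathbb B_r(x)}|U|^2+r^2|\nabla U|^2,$$
$$N(x,r)=\log_2\frac{E(x,2r)}{E(x,r)},\qquad \Theta(x,r)=T^{-4}+\log\frac1{E(x,r)}.$$
We call $N(x,r)$ the doubling index. Note that $E\le1$, and that $E$ is monotone with respect to inclusion of balls.

We will rescale in space but not in time. For $\mathbb B_{2r}(x)\subset D$ and $r\le\frac12$, let
$$\tilde U(y,t)=r^{\frac n2}U(x+ry,t),\qquad \tilde w(y,t)=r^{\frac n2+1}w(x+ry,t),\qquad \tilde W=\chi\tilde w.$$
Then $E(x,\rho r)^2=\int_{\mathbb R}\int_{\mathbb B_\rho}|\tilde U|^2+\rho^2|\nabla\tilde U|^2$. In $\mathbb B_2\times\mathbb R$ we have
\begin{equation}\label{scaled}
\triangle\tilde U=\dv\tilde W,\qquad r^2\partial_t\tilde W-\triangle\tilde W=\dv G+g,
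\end{equation}
where $g=r^2\chi'\tilde w$ and $\|\tilde w\|\le M$. By (\ref{system}) and (\ref{chi}), for every $A\ge2$,
\begin{equation}\label{errors}
\begin{gathered}
|\tilde W|\le M|\nabla\tilde U|,\qquad |G|\le Mr(|\tilde U|+|\nabla\tilde U|),\\
|g|\le4r^2T^{-1}A^{5/4}\big(|\tilde W|+e^{-A}|\tilde w|\big).
\end{gathered}
\end{equation}

The next proposition says that $\log E$ is almost convex in $\log r$. It is proved in Section 4.

\begin{proposition}\label{three}
Given $L\ge4$ and $0<\delta<1$, there exist $r_0\le\frac14$ and $N_0\ge1$ with the following property. Suppose that $r\le r_0$, $\mathbb B_{2r}(x)\subset D$, $r/L\le r_1\le r_2\le r_3\le2r$ and
$$4\tau\ge\max\{N_0,\ r\Theta(x,r_3)\}.$$
Then
$$r_2^{-\tau}E(x,r_2)\le e^{\delta\tau}\max\{r_1^{-\tau}E(x,r_1),\ r_3^{-\tau}E(x,r_3)\}.$$
\end{proposition}

We use it in the form of an almost monotonicity statement.

\begin{lemma}\label{mono}
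Given $L\ge4$ and $0<\delta<1$, there exist $r_0\le\frac14$ and $N_0\ge1$ with the following property. Suppose that $r\le r_0$, $\mathbb B_{2r}(x)\subset D$,
$$r/L\le r_1\le r_2\le r_3,\qquad 2r_3\le r_4\le2r,\qquad 4\lambda\ge\max\{N_0,\ r\Theta(x,r_4)\}.$$
If $E(x,r_4)\le(r_4/r_3)^\lambda E(x,r_3)$, then
$$E(x,r_2)\le2^{\delta\lambda}(r_2/r_1)^\lambda E(x,r_1).$$
\end{lemma}

\begin{proof}
Choose $\theta\in(0,1)$ with $(2L)^\theta\le2^\delta$. We apply Proposition \ref{three} with $\delta'=\theta/8$ and $\tau=(1+\theta)\lambda$. Let $J(\rho)=\rho^{-\tau}E(x,\rho)$. Since $\Theta(x,r_4)$ is finite, $J(r_4)>0$, and the hypothesis gives
$$J(r_4)\le2^{-\theta\lambda}J(r_3)<e^{-2\delta'\tau}J(r_3).$$
The proposition for the radii $r_2,r_3,r_4$ then yields $J(r_3)\le e^{\delta'\tau}J(r_2)$. Hence $e^{\delta'\tau}J(r_4)<J(r_2)$. The proposition for $r_1,r_2,r_4$ now yields $J(r_2)\le e^{\delta'\tau}J(r_1)$. It remains to note that $e^{\delta'\tau}(r_2/r_1)^{\theta\lambda}\le(2L)^{\theta\lambda}$.
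\end{proof}

Fix a compact connected set $D''\subset D$ containing $D'$ and a neighborhood of $\supp\mu$. We always take $r_0$ so small that $\mathbb B_{4r_0}(x)\subset D$ for $x\in D''$. We may assume that $U\not\equiv0$ in $D'\times\mathbb R$, and we put
$$\mathcal N=T^{-4}+\log\frac1{\|U\|_{L^2(D'\times\mathbb R)}}.$$

\begin{lemma}\label{chain}
Let $r_0$ and $N_0$ be as in Lemma \ref{mono}. Then $\Theta(x,r_0)+N(x,r_0)\le C\mathcal N$ for all $x\in D''$, where $C$ may depend on $r_0$ and $N_0$.
\end{lemma}

\begin{proof}
Let $\lambda(x)=N_0+T^{-4}+\log_2(1/E(x,r_0))$. By a covering of $D'$, we have $\lambda(x)\le C\mathcal N$ at some $x\in D''$. Wherever $\lambda(x)$ is finite, $E(x,2r_0)\le1\le2^{\lambda(x)}E(x,r_0)$. So Lemma \ref{mono} gives $E(x,r_0/4)\ge8^{-\lambda(x)}E(x,r_0)$. It follows that $\lambda(x')\le4\lambda(x)$ if $|x'-x|\le r_0/2$. Any two points of $D''$ are joined by a bounded number of such steps. Finally, $\Theta(x,r_0)$ and $N(x,r_0)$ are at most $\lambda(x)$.
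\end{proof}

\section{Propagation of smallness from measurable sets}

Let $K\ge4$ be an integer and $0<\delta<1$, both to be chosen. Take $r_0$ and $N_0$ from Lemma \ref{mono} with $L=K$. We are free to decrease $r_0$ and to increase $N_0$, and we assume $r_0\log(2K)\le1$.

Cubes are half-open and parallel to the axes. The diameter of $Q$ is denoted by $r_Q$. The children of $Q$ are its $K^n$ equal subcubes, and descendants are defined by iteration. For $\overline Q\subset D''$ with $r_Q\le r_0$, set
$$\Theta(Q)=\sup_{x\in\overline Q}\Theta(x,r_Q),\qquad N(Q)=\max\Big\{N_0,\ \sup_{x\in\overline Q}N(x,r_Q),\ r_Q\Theta(Q)\Big\}.$$
The last entry in $N(Q)$ accounts for the cut-off in time. We only consider cubes with $\Theta(Q)<\infty$.

Write $r=r_Q$ and $N=N(Q)$. Lemma \ref{mono} with $r_3=r$, $r_4=2r$ and $\lambda=N$ shows that
\begin{equation}\label{growth}
E(x,r_2)\le2^{\delta N}(r_2/r_1)^NE(x,r_1)\qquad\mbox{for } x\in\overline Q,\quad r/K\le r_1\le r_2\le r.
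\end{equation}
In particular,
\begin{equation}\label{theta}
\Theta(x,\rho)\le\Theta(Q)+N\log(2K)\le2N/r\qquad\mbox{for } x\in\overline Q,\quad r/K\le\rho\le r.
\end{equation}
Therefore every child $q$ of $Q$ satisfies
\begin{equation}\label{child}
\Theta(q)\le\Theta(Q)+N\log(2K),\qquad r_q\Theta(q)\le N/2,\qquad N(q)\le(1+\delta)N.
\end{equation}

The following version of Logunov's simplex lemma shows that the points of almost maximal index lie near a hyperplane at all intermediate scales.

\begin{lemma}\label{simplex}
For every integer $k\ge2$ there exist $c\in(0,\frac14)$ and an integer $K_0\ge4$, depending only on $n$ and $k$, such that the following holds if $K\ge K_0$ and if $\delta$ is small and $N_0$ is large in terms of $n$ and $k$. Let
$$\mathcal B=\{x\in\overline Q:\ N(x,r/K)>(1-c)N\}.$$
If $P\subset Q$ is a cube of diameter $d\in[r/K,r/K_0]$, then $\mathcal B\cap\overline P$ lies in a slab of width $d/k$.
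\end{lemma}

\begin{proof}
We begin with the constants. Set
$$a=\frac d{4nk},\qquad \varrho=\frac{d^2}a,\qquad \rho=\varrho-\frac a4,\qquad e^{2\gamma}=\frac\varrho\rho,\qquad R=\max\Big\{2\varrho,\frac d\gamma\Big\}.$$
The number $\gamma>0$ and the ratios of these lengths to $d$ depend only on $n$ and $k$. Let $c=\gamma/(4\log(R/\rho))$, and choose $K_0\geq4$ with $R+d\le K_0d$.

Suppose that $S=\mathcal B\cap\overline P$ lies in no slab of width $d/k$. By John's ellipsoid theorem, the closed convex hull of $S$ contains a ball $\mathbb B_{2a}(x_0)$. Thus $x_0\in\overline P$, and for each unit vector $e$ there is $x\in S$ with $(x-x_0)\cdot e\ge a$. For this point,
$$|x_0+\varrho e-x|^2\le\varrho^2-2a\varrho+d^2\le(\varrho-a/2)^2,\qquad |x_0-x|\le d\le\varrho-a/2.$$
So the segment from $x_0$ to $x_0+\varrho e$ stays within $\varrho-a/2$ of $x$. Consequently $\mathbb B_\varrho(x_0)$ is covered by the balls $\mathbb B_\rho(x)$, where $x$ runs over a maximal $\frac a4$-separated subset of $S$. The number of these balls is bounded in terms of $n$ and $k$. Hence
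$$E(x_0,\varrho)\le C(n,k)E(x,\rho)\qquad\mbox{for some } x\in S.$$

We have $\mathbb B_R(x)\subset\mathbb B_{R+d}(x_0)$ and $(R+d)/\varrho\le e^{-\gamma}R/\rho$. Using (\ref{growth}) at $x_0$, we obtain
\begin{align*}
E(x,R)\le E(x_0,R+d)&\le C(n,k)\,2^{\delta N}e^{-\gamma N}(R/\rho)^NE(x,\rho)\\
&\le e^{-\gamma N/2}(R/\rho)^NE(x,\rho)=(R/\rho)^{(1-2c)N}E(x,\rho),
\end{align*}
provided that $\delta$ is small and $N_0$ is large. Now apply Lemma \ref{mono} at $x$ with the radii $r/K$, $2r/K$, $\rho$, $R$ and with $\lambda=(1-2c)N\ge N/2$. The condition on $\lambda$ holds by (\ref{theta}). For $\delta\le c$ we get
$$N(x,r/K)\le(1+\delta)(1-2c)N\le(1-c)N,$$
which contradicts $x\in\mathcal B$.
\end{proof}

We now fix the parameters. Divide a cube of diameter $d$ into $k^n$ equal subcubes. A slab of width $d/k$ meets the closures of at most $C_nk^{n-1}$ of them. Since $s>n-1$, we can choose $k$ with $C_nk^{n-1}\le\frac12k^s$. This determines $c$ and $K_0$. Next let $K=K_0k^j$, where $j$ is so large that $2^{-j}K_0^n\le\frac18$. Put $\beta=(s-n+1)/2$. Choose $m\ge1$, and then $\delta$ as small as Lemma \ref{simplex} requires, so that
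\begin{equation}\label{param}
K^{n-s}(1-c)^m\le\tfrac14,\qquad (1+\delta)^m\le\min\{2,K^\beta\}.
\end{equation}
Finally fix $N_0$. Only $r_0$ will still be decreased.

\begin{lemma}\label{large}
If $N(Q)\ge2N_0$, then the children $q$ of $Q$ satisfy
\begin{equation}\label{contract}
\sum_q r_q^s\,N(q)^m\le\tfrac12\,r_Q^s\,N(Q)^m.
\end{equation}
\end{lemma}

\begin{proof}
Divide $Q$ into $K_0^n$ equal cubes, and then divide each cube into $k^n$ equal cubes, $j$ times in succession. By Lemma \ref{simplex}, the number of children whose closure meets $\mathcal B$ is at most
$$K_0^n(C_nk^{n-1})^j\le2^{-j}K_0^nk^{js}\le\tfrac18K^s.$$
For these we use $N(q)\le(1+\delta)N$. For the other children, (\ref{child}) gives
$$N(q)\le\max\{N_0,\ (1-c)N,\ N/2\}=(1-c)N.$$
So the left side of (\ref{contract}) is at most $\big(\frac18(1+\delta)^m+K^{n-s}(1-c)^m\big)r_Q^sN^m$, and (\ref{param}) finishes the proof.
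\end{proof}

Let $\mathcal U(x)=\|U(x,\cdot)\|_{L^2(\mathbb R)}$, which is defined for $\mu$-almost every $x$. The next lemma, proved in the Appendix, deals with cubes of bounded index.

\begin{lemma}\label{base}
There exist $j_0$, $\epsilon_0>0$ and $C_0$, independent of $r_0$, such that the following holds for small $r_0$. If $N(Q)<2N_0$, then there are a family $\mathcal F(Q)$ of disjoint descendants of $Q$, of generation at most $j_0$, and a set $X_Q\subset Q$, such that
$$\sum_{q\in\mathcal F(Q)}(r_q/r_Q)^{s-\beta}\le\tfrac12,\qquad \mu(X_Q)\le C_0r_Q^{s+1},$$
and $\mathcal U\ge\epsilon_0e^{-\Theta(Q)}$ at $\mu$-almost every point of $Q$ outside $X_Q$ and the cubes of $\mathcal F(Q)$.
\end{lemma}

These two lemmas combine into a tree of cubes.

\begin{proof}[Proof of Theorem \ref{th3}]
If $N(Q)\ge2N_0$, let $\mathcal F(Q)$ be the family of children of $Q$ and let $X_Q=\emptyset$. Otherwise take $\mathcal F(Q)$ and $X_Q$ from Lemma \ref{base}. By (\ref{child}) and (\ref{param}), every descendant $q$ of $Q$ has $N(q)^m\le(r_q/r_Q)^{-\beta}N(Q)^m$. Thus (\ref{contract}), with the sum taken over $\mathcal F(Q)$, holds in both cases. By (\ref{child}) again,
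\begin{equation}\label{loss}
\Theta(q)\le\Theta(Q)+CN(Q)\qquad\mbox{for } q\in\mathcal F(Q).
\end{equation}

Cover $\supp\mu$ by a grid of cubes of diameter $r_0$. One of them, $Q_0$, satisfies $\mu(Q_0)\ge c_0r_0^n\mu(D)$, with $c_0$ depending only on $n$ and $D$. Let $X$ be the union of the sets $X_Q$ over $Q_0$ and all its descendants. Since $s+1>n$,
$$\mu(X)\le C_0\sum_{i\ge0}K^{in}(K^{-i}r_0)^{s+1}\le Cr_0^{s+1}.$$
We now fix $r_0$ so small that $\mu(X)\le\frac14\mu(Q_0)$. Lemma \ref{chain} gives
\begin{equation}\label{start}
\Theta(Q_0)+N(Q_0)\le C\mathcal N.
\end{equation}

Let $\mathcal G_0=\{Q_0\}$ and $\mathcal G_{i+1}=\bigcup_{Q\in\mathcal G_i}\mathcal F(Q)$. The cubes in each $\mathcal G_i$ are disjoint. Put
$$\nu_i=\sum_{Q\in\mathcal G_i}N(Q)1_Q,\qquad \Sigma=\sum_{i\ge0}\nu_i.$$
From (\ref{frost}) and (\ref{contract}),
$$\int\nu_i^m\,d\mu\le\sum_{Q\in\mathcal G_i}r_Q^sN(Q)^m\le2^{-i}r_0^sN(Q_0)^m.$$
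Minkowski's inequality and (\ref{start}) yield $\|\Sigma\|_{L^m(\mu)}\le C\mathcal N$. By Chebyshev's inequality, $\Sigma\le C_1\mathcal N$ outside a set of $\mu$-measure at most $\frac14\mu(Q_0)$.

Consider $x\in Q_0\setminus X$ with $\Sigma(x)\le C_1\mathcal N$. Since every index is at least $1$, there is a last cube $Q$ of the tree containing $x$. The point $x$ is not covered by $\mathcal F(Q)$, so $N(Q)<2N_0$. Apart from a $\mu$-null set of such points, Lemma \ref{base} and (\ref{loss}) give
$$\log\frac1{\mathcal U(x)}\le\log\frac1{\epsilon_0}+\Theta(Q)\le C+\Theta(Q_0)+C\Sigma(x)\le C\mathcal N.$$
These points form a set of measure at least $\frac12\mu(Q_0)$. Therefore, for some $C_2>1$,
$$\|\mathcal U\|_{L^2(\mu)}\ge e^{-C_2\mathcal N}=e^{-C_2/T^4}\|U\|_{L^2(D'\times\mathbb R)}^{C_2}.$$
Since $\chi\le1$, and $\chi$ is bounded below by an absolute constant on $(\frac T4,\frac{3T}4)$, the theorem follows with $\alpha=1/C_2$.
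\end{proof}

\section{Carleman estimates}

In this section we prove Proposition \ref{three}. We need one Carleman estimate, which covers the heat operator and the Laplacian at the same time. Estimates with right sides in $H^{-1}$ are known, see \cite{FL} and \cite{IY}. We give the proof for our weight
$$\phi(y)=-\log|y|+\eta\log^2|y|,\qquad 0<\eta\le\tfrac14.$$

\begin{lemma}\label{carl}
Let $L\ge4$. There exists $C=C(n,L,\eta)$ with the following property. Suppose that $\sigma\ge0$, that $h,G,g\in L^2(\mathbb R^{n+1})$ vanish unless $\frac1{2L}\le|y|\le2$, and that
$$\sigma\partial_th-\triangle h=\dv G+g.$$
Then for $\tau\ge C$,
\begin{equation}\label{carle}
\tau\|e^{\tau\phi}h\|+\|e^{\tau\phi}\nabla h\|\le C\tau^{\frac12}\big(\|e^{\tau\phi}G\|+\tau^{-1}\|e^{\tau\phi}g\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $P_\tau=e^{\tau\phi}(\sigma\partial_t-\triangle)e^{-\tau\phi}=\mathcal S+\mathcal A$, where
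$$\mathcal S=-\triangle-\tau^2|\nabla\phi|^2,\qquad \mathcal A=\sigma\partial_t+2\tau\nabla\phi\cdot\nabla+\tau\triangle\phi.$$
Let $z$ be a real test function supported in $\{\frac1{4L}<|y|<4\}\times\mathbb R$. Since $\langle\mathcal Sz,\partial_tz\rangle=0$, integration by parts gives
$$2\langle\mathcal Sz,\mathcal Az\rangle=4\tau\int\nabla^2\phi(\nabla z,\nabla z)+4\tau^3\int\nabla^2\phi(\nabla\phi,\nabla\phi)z^2-\tau\int(\triangle^2\phi)z^2.$$
Let $\kappa=(1-2\eta\log|y|)|y|^{-2}$, which is bounded below by a positive constant on the annulus. The Hessian of $\phi$ has the radial eigenvalue $\kappa+2\eta|y|^{-2}$ and the tangential eigenvalue $-\kappa$. Moreover,
\begin{equation}\label{grad}
\int\kappa|\nabla z|^2=\langle\mathcal Sz,\kappa z\rangle+\tau^2\int\kappa|\nabla\phi|^2z^2+\frac12\int(\triangle\kappa)z^2.
\end{equation}
Use $\nabla^2\phi(\nabla z,\nabla z)\ge-\kappa|\nabla z|^2$ and (\ref{grad}). The terms containing $\tau^3\kappa$ cancel, and we are left with
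$$\|P_\tau z\|^2\ge\|\mathcal Sz\|^2+8\eta\tau^3\int|y|^{-2}|\nabla\phi|^2z^2-C\tau\|\mathcal Sz\|\|z\|-C\tau\|z\|^2.$$
For large $\tau$ the right side is at least $\frac12\|\mathcal Sz\|^2+c\tau^3\|z\|^2$. Using (\ref{grad}) once more,
\begin{equation}\label{L2}
\tau^{\frac32}\|z\|+\tau^{\frac12}\|\nabla z\|\le C\|P_\tau z\|.
\end{equation}
By approximation, (\ref{L2}) holds for all $z$ supported in a compact part of the annulus, for all times, with $z,\nabla z,P_\tau z\in L^2$.

Now let $\mathcal R=\|e^{\tau\phi}G\|+\tau^{-1}\|e^{\tau\phi}g\|$. The Fourier transform shows that $\nabla h\in L^2$. We have
$$P_\tau(e^{\tau\phi}h)=\dv(e^{\tau\phi}G)+e^{\tau\phi}(g-\tau G\cdot\nabla\phi).$$
Solve $(\sigma\partial_t-\triangle+\tau^2)z_0=P_\tau(e^{\tau\phi}h)$ in $\mathbb R^{n+1}$ by the Fourier transform. Then $\tau\|z_0\|+\|\nabla z_0\|\le C\mathcal R$. Take $\psi\in C_0^\infty(\{\frac1{4L}<|y|<4\})$ equal to $1$ near $\{\frac1{2L}\le|y|\le2\}$. The function $z=e^{\tau\phi}h-\psi z_0$ satisfies
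$$\|P_\tau z\|\le C(\tau^2\|z_0\|+\tau\|\nabla z_0\|)\le C\tau\mathcal R.$$
Applying (\ref{L2}) to $z$ gives (\ref{carle}).
\end{proof}

We apply the lemma twice, first to the parabolic equation in (\ref{scaled}) and then to the elliptic one.

\begin{proof}[Proof of Proposition \ref{three}]
Choose $\eta$ with $\eta(1+\log^2(2L))=\delta/2$. Let $\rho_i=r_i/r$ and $E_i=E(x,r_i)$. If $\rho_2\ge e^{-\eta}\rho_3$, the claim follows from $E_2\le E_3$, so we assume the opposite. Take a cut-off function $0\le\zeta(y)\le1$ such that
\begin{itemize}
\item $\zeta=1$ for $\rho_1\le|y|\le e^{-\eta}\rho_3$,
\item $\zeta$ is supported in $\{e^{-\eta}\rho_1<|y|<\rho_3\}$,
\item $|\nabla\zeta|+|\nabla^2\zeta|\le C$.
\end{itemize}
From (\ref{scaled}),
\begin{align*}
(r^2\partial_t-\triangle)(\zeta\tilde W)&=\dv(\zeta G-2\tilde W\otimes\nabla\zeta)+\zeta g-G\nabla\zeta+\tilde W\triangle\zeta,\\
\triangle(\zeta\tilde U)&=\dv(\zeta\tilde W+2\tilde U\otimes\nabla\zeta)-\tilde W\nabla\zeta-\tilde U\triangle\zeta.
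\end{align*}
Let
$$X=\|e^{\tau\phi}\zeta\tilde U\|+\|e^{\tau\phi}\nabla(\zeta\tilde U)\|,\qquad Y=\|e^{\tau\phi}\zeta\tilde W\|,\qquad Z=e^{\delta\tau/2}\max_{i=1,3}\rho_i^{-\tau}E_i.$$
The derivatives of $\zeta$ are supported in the two shells $e^{-\eta}\rho_i\le|y|\le\rho_i$, $i=1,3$, on which $e^{\tau\phi}\le e^{\delta\tau/2}\rho_i^{-\tau}$. So the weighted norms of all terms containing these derivatives are at most $CZ$.

In (\ref{errors}) we take $A=\tau\log(2L)+\log(1/E_3)$, which is at least $2$ for large $N_0$. Then $e^{-A}e^{\tau\phi}\le Z$ on the support of $\zeta$. Write $\Theta=\Theta(x,r_3)$. Since $T^{-1}\le\Theta^{1/4}$ and $\Theta\le4\tau/r$,
$$4r^2T^{-1}A^{5/4}\le Cr^2(\tau+\Theta)^{3/2}\le Cr^{1/2}\tau^{3/2}.$$
Hence $\|e^{\tau\phi}\zeta g\|\le Cr^{1/2}\tau^{3/2}(Y+Z)$. Lemma \ref{carl}, with $\sigma=r^2$ and with $\sigma=0$, gives
$$\tau^{\frac12}Y\le C\big(rX+Z+r^{\frac12}\tau^{\frac12}(Y+Z)\big),\qquad X\le C\tau^{\frac12}(Y+Z).$$
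For small $r_0$ we absorb $Y$ in the first inequality, substitute in the second, and absorb $X$. The result is $X\le C\tau^{1/2}Z$.

On $\rho_1\le|y|\le\rho_2$ we have $\zeta=1$ and $e^{\tau\phi}\ge\rho_2^{-\tau}$. Therefore
$$\rho_2^{-\tau}E_2\le C(\rho_1^{-\tau}E_1+X)\le C\tau^{\frac12}Z.$$
If $N_0$ is large, then $C\tau^{1/2}\le e^{\delta\tau/2}$, and the proposition follows.
\end{proof}

\section{Observability and controllability}

In this section $u$ is either $\varphi(T-t)$, where $\varphi$ solves (\ref{adj}), or a solution of the heat equation in Corollary \ref{cor1}. In both cases $u$ satisfies (\ref{system}). On every interval $I=(t_1,t_2)$ of length $\ell\le1$ we have the energy estimate
\begin{equation}\label{energy}
\sup_I\|u(t)\|_{L^2(\Omega)}+\|\nabla u\|_{L^2(\Omega\times I)}+\|u\|_{L^{2+4/n}(\Omega\times I)}\le C\|u(t_1)\|_{L^2(\Omega)}.
\end{equation}
We quote the known observability from a fixed ball $\mathbb B\Subset\Omega$:
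\begin{equation}\label{open}
\|u(t_2)\|_{L^2(\Omega)}\le e^{C/\ell^4}\|u\|_{L^2(\mathbb B\times I)},
\end{equation}
with $C$ independent of $I$. For (\ref{adj}), this follows from (\ref{energy}) and the global Carleman inequality \cite[Theorem 1]{FGIP}, used on $I$ with its parameter $\lambda$ fixed and its parameter $s$ a fixed multiple of $\ell^4$. The regularity required of $\bar y$ there is implied by (\ref{ybar}). For the heat equation, (\ref{open}) holds even with $e^{C/\ell}$, see \cite{FI} and \cite{FG}.

The next proof uses the telescoping argument of \cite{Mi} and \cite{PW}.

\begin{proof}[Proof of Theorem \ref{th2} and Corollary \ref{cor1}]
Apply (\ref{open}) on the middle half of $I$, and Theorem \ref{th3} on $I$ with $D=\Omega$ and $D'=\mathbb B$. With (\ref{energy}), this gives
$$\|u(t_2)\|_{L^2(\Omega)}\le e^{C/\ell^4}\|u\|_{L^2(\mu\times I)}^\alpha\|u(t_1)\|_{L^2(\Omega)}^{1-\alpha}.$$
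Applying (\ref{trace}) to $|u|^{2+2/n}$, we find
$$\int_I\int|u|^{2+\frac2n}\,d\mu\,dt\le C\|u\|_{L^{2+4/n}(\Omega\times I)}^{1+\frac2n}\|\nabla u\|_{L^2(\Omega\times I)}\le C\|u(t_1)\|_{L^2(\Omega)}^{2+\frac2n}.$$
By H\"older's inequality we may therefore replace $\|u\|_{L^2(\mu\times I)}$ by $\mathcal O(I)=\int_I\int|u|\,d\mu\,dt$, after decreasing $\alpha$. Young's inequality then gives a constant $C_1$ such that
\begin{equation}\label{tele}
e^{-C_1/\ell^4}\|u(t_2)\|_{L^2(\Omega)}-e^{-(C_1+1)/\ell^4}\|u(t_1)\|_{L^2(\Omega)}\le\mathcal O(I).
\end{equation}
Let $\theta^4=C_1/(C_1+1)$ and $a_j=t_1+\theta^j\ell$. The intervals $(a_{j+1},a_j)$ have lengths $\ell_j=(1-\theta)\theta^j\ell$, so $(C_1+1)/\ell_j^4=C_1/\ell_{j+1}^4$. We write (\ref{tele}) on each of them and sum over $j\ge0$. The left side telescopes, and we obtain $e^{-C_1/\ell_0^4}\|u(t_2)\|_{L^2(\Omega)}\le\mathcal O(I)$. This proves both statements.
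\end{proof}

For the nonlinear problem we use linear controls on successive time intervals, with a quadratic error at each step. A similar iteration appears in \cite{ACU}.

\begin{proof}[Proof of Theorem \ref{th1}]
The difference $z=y-\bar y$ must be solenoidal, vanish on $\partial\Omega$, and solve
\begin{equation}\label{lin}
\partial_tz-\triangle z+\dv(\bar y\otimes z+z\otimes\bar y)+\nabla\pi=v\mu+\dv F
\end{equation}
with $F=-z\otimes z$. We first regard $F$ as given. By (\ref{pot}), $v\mu=\dv G$, where $G$ is the gradient of the Newtonian potential of $v\mu$ and $|G|\le C\|v\|_{L^\infty(\mu\times dt)}$.

Let $A$ be the Stokes operator and $\mathbb P$ the Leray projection. The semigroup $e^{-tA}$ is strongly continuous on $H\cap L^4$ by \cite{G}. Since $A^{-1/2}\mathbb P\dv$ is bounded on $L^2$ and $D(A^{3/8})\subset L^4$ for $n\le3$,
$$\|e^{-tA}\mathbb P\dv F\|_{L^4}\le Ct^{-7/8}\|F\|_{L^2}.$$
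Let $I=(t_1,t_2)\subset(0,T)$ have length $\ell\le1$, and let $\mathcal X=C(\overline I;H\cap L^4)$. Duhamel's formula and Gronwall's inequality for an integrable kernel show that the weak solution of (\ref{lin}) satisfies
\begin{equation}\label{X}
\|z\|_{\mathcal X}\le C_1\big(\|z(t_1)\|_{L^4}+\|v\|_{L^\infty(\mu\times dt)}+\|F\|_{L^\infty(I;L^2)}\big).
\end{equation}

For $F=0$ and every solution $\varphi$ of (\ref{adj}),
$$\langle z(t_2),\varphi(t_2)\rangle=\langle z(t_1),\varphi(t_1)\rangle+\int_I\int v\cdot\varphi\,d\mu\,dt.$$
By Theorem \ref{th2}, the functional $\varphi\mapsto-\langle z(t_1),\varphi(t_1)\rangle$ is bounded in the norm of $L^1(\mu\times dt)$. The Hahn--Banach theorem provides a control $v$ whose linear solution $z_L$ has $z_L(t_2)=0$ and
$$\|v\|_{L^\infty(\mu\times dt)}+\|z_L\|_{\mathcal X}\le e^{C/\ell^4}\|z(t_1)\|_{L^4}.$$
We keep this control and look for the nonlinear solution as $z=z_L+z'$. Then $z'$ solves (\ref{lin}) with zero initial value, no control, and $F=-(z_L+z')\otimes(z_L+z')$. If $\|z_L\|_{\mathcal X}\le1/(8C_1)$, then (\ref{X}) gives a contraction on the ball $\|z'\|_{\mathcal X}\le\|z_L\|_{\mathcal X}$. Its fixed point satisfies $\|z'\|_{\mathcal X}\le4C_1\|z_L\|_{\mathcal X}^2$.

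Now divide $(0,\min\{T,1\})$ into consecutive intervals $I_j$, $j\ge0$, with lengths proportional to $(j+1)^{-2}$. Let $m_j$ be the $L^4$ norm of $z$ at the left endpoint of $I_j$. By the previous step there are numbers $\Gamma_j=e^{C_2(j+1)^8}$ such that, whenever $\Gamma_jm_j\le1$, the solution continues through $I_j$ with
$$\|v\|_{L^\infty(\mu\times I_j)}+\sup_{I_j}\|z\|_{L^4}\le\Gamma_jm_j,\qquad m_{j+1}\le\Gamma_jm_j^2.$$
The product $\Gamma=\prod_j\Gamma_j^{2^{-j}}$ is finite. If $\Gamma m_0\le\frac12$, induction gives $\Gamma_jm_j\le(\Gamma m_0)^{2^j}$ for all $j$. Hence the construction never stops, $|v|\le\Gamma m_0$, and $z(t)\to0$ in $L^4$ as $t\to\min\{T,1\}$. The energy estimate gives $z\in L^2(V)$ up to that time. We extend $v$ and $z$ by zero afterwards.
\end{proof}

\begin{remark}
The control set is fixed in time. Our argument integrates in $t$ before subdividing in $x$, and it does not treat general measurable subsets of $\Omega\times(0,T)$. We also make no claim that the power $4$ in the cost is optimal.
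\end{remark}

\section{Appendix}

It remains to treat cubes of bounded index. On such a cube, $U$ is close to an analytic function of $x$ with values in $L^2(\mathbb R)$.

\begin{proof}[Proof of Lemma \ref{base}]
Let $x_Q$ be the center of $Q$ and $r=r_Q$. We use (\ref{scaled}) at $x_Q$, and divide $\tilde U,\tilde W,G,g$ by $E(x_Q,r)$ without changing notation. The cube $Q$ becomes a fixed cube $\hat Q\subset\overline{\mathbb B_{1/2}}$. Since $N(x_Q,r)<2N_0$,
$$\|\tilde U\|_{L^2(\mathbb R;H^1(\mathbb B_1))}=1,\qquad \|\tilde U\|_{L^2(\mathbb R;H^1(\mathbb B_2))}+\|\tilde W\|_{L^2(\mathbb B_2\times\mathbb R)}\le C.$$
The constants in this proof may depend on $N_0$ and $K$, but not on $r_0$. Take $A=2+\log(1/E(x_Q,r))$ in (\ref{errors}). As $\Theta(Q)\le2N_0/r$, we get $r^2T^{-1}A^{5/4}\le Cr^2\Theta(Q)^{3/2}\le Cr^{1/2}$. Thus $\|G\|+\|g\|\le Cr^{1/2}$ on $\mathbb B_2\times\mathbb R$.

Using the Fourier transform in $t$ and the Lax--Milgram theorem, solve
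$$r^2\partial_tW_1-\triangle W_1=\dv G+g,\qquad \triangle U_1=\dv W_1$$
in $L^2(\mathbb R;H^1_0(\mathbb B_2))$. The time derivative does not contribute to the energy identity, so
\begin{equation}\label{small}
\|U_1\|_{L^2(\mathbb R;H^1(\mathbb B_2))}+\|W_1\|_{L^2(\mathbb R;H^1(\mathbb B_2))}\le Cr^{1/2}.
\end{equation}
The pair $(U_0,W_0)=(\tilde U-U_1,\tilde W-W_1)$ solves (\ref{scaled}) with $G=0$ and $g=0$. For the same reason it satisfies the Caccioppoli inequality
$$\|\nabla(U_0,W_0)\|_{L^2(\mathbb B_\rho\times\mathbb R)}\le\frac C{\rho'-\rho}\|(U_0,W_0)\|_{L^2(\mathbb B_{\rho'}\times\mathbb R)},\qquad 1\le\rho<\rho'\le2,$$
uniformly in $r$. Its spatial derivatives solve the same system. Iterating on concentric balls and using the Sobolev embedding, we obtain
$$\sup_{y\in\mathbb B_{3/2}}\|\partial_y^\gamma U_0(y,\cdot)\|_{L^2(\mathbb R)}\le C_1^{|\gamma|+1}|\gamma|!\qquad\mbox{for all multi-indices }\gamma.$$

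For small $r_0$, (\ref{small}) gives $\|U_0\|_{L^2(\mathbb R;H^1(\mathbb B_1))}\ge\frac12$. So at some point of $\mathbb B_1$, either $U_0$ or one of its first derivatives has $L^2(\mathbb R)$ norm at least $c_1$. Pairing with the corresponding unit vector $e$ of $L^2(\mathbb R)$, we see that the scalar function $h(y)=\langle U_0(y,\cdot),e\rangle$ belongs to
$$\mathcal K=\big\{h\in C^\infty(\mathbb B_{3/2}):\ |\partial^\gamma h|\le C_1^{|\gamma|+1}|\gamma|!\ \mbox{ for all }\gamma,\ \ \|h\|_{C^1(\overline{\mathbb B_1})}\ge c_1\big\}.$$
This family is compact in $C^1(\overline{\mathbb B_1})$, and it consists of nonzero real analytic functions.

The zero set of any $h_*\in\mathcal K$ has dimension at most $n-1<s-\beta$. Hence its intersection with the closure of $\hat Q$ is covered by finitely many open balls, with the sum of the $(s-\beta)$-th powers of their radii as small as we please. Inside $\hat Q$, each ball is covered by a bounded number of descendants of comparable size. Keeping the maximal ones, we get a finite disjoint family with $\sum r_q^{s-\beta}\le\frac12$, outside which $|h_*|\ge3\epsilon(h_*)>0$ in $\hat Q$. Outside the same family, $|h|\ge2\epsilon(h_*)$ for all $h$ with $\sup_{\mathbb B_1}|h-h_*|<\epsilon(h_*)$. By compactness, finitely many functions $h_*$ suffice for all of $\mathcal K$. Let $\epsilon_0$ be the least of the numbers $\epsilon(h_*)$, and let $j_0$ be the largest generation that occurs. We define $\mathcal F(Q)$ by scaling back the family associated with our $h$.

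Finally, let $\hat X$ be the set of $y\in\hat Q$ with $\|U_1(y,\cdot)\|_{L^2(\mathbb R)}>\epsilon_0$, and let $X_Q=x_Q+r\hat X$. The measure $\hat\mu(S)=r^{-s}\mu(x_Q+rS)$ also satisfies (\ref{frost}). By (\ref{trace}), (\ref{small}) and Chebyshev's inequality, $\hat\mu(\hat X)\le C\epsilon_0^{-2}r$. That is, $\mu(X_Q)\le C_0r^{s+1}$. At $\hat\mu$-almost every point of $\hat Q$ outside $\hat X$ and the chosen cubes,
$$\|\tilde U(y,\cdot)\|_{L^2(\mathbb R)}\ge|h(y)|-\epsilon_0\ge\epsilon_0.$$
In the original variables this reads $\mathcal U\ge\epsilon_0r^{-n/2}E(x_Q,r)\ge\epsilon_0e^{-\Theta(Q)}$, as claimed.
\end{proof}

\begin{thebibliography}{GLMO}

\bibitem[ACU]{ACU} F. Alabau-Boussouira, P. Cannarsa and C. Urbani, Exact controllability to eigensolutions for evolution equations of parabolic type via bilinear control, NoDEA 29 (2022).

\bibitem[AE]{AE} J. Apraiz and L. Escauriaza, Null-control and measurable sets, ESAIM Control Optim. Calc. Var. 19 (2013).

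\bibitem[AEWZ]{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, Observability inequalities and measurable sets, J. Eur. Math. Soc. 16 (2014).

\bibitem[BM]{BM} N. Burq and I. Moyano, Propagation of smallness and control for heat equations, J. Eur. Math. Soc. 25 (2023).

\bibitem[CSZ]{CSZ} F. W. Chaves-Silva, D. A. Souza and C. Zhang, Observability inequalities on measurable sets for the Stokes system and applications, SIAM J. Control Optim. 58 (2020).

\bibitem[EMZ]{EMZ} L. Escauriaza, S. Montaner and C. Zhang, Analyticity of solutions to parabolic evolutions and applications, SIAM J. Math. Anal. 49 (2017).

\bibitem[EV]{EV} L. Escauriaza and S. Vessella, Optimal three cylinder inequalities for solutions to parabolic equations with Lipschitz leading coefficients, Contemp. Math. 333 (2003).

\bibitem[FL]{FL} C. Fabre and G. Lebeau, Prolongement unique des solutions de l'\'equation de Stokes, Comm. Partial Differential Equations 21 (1996).

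\bibitem[FG]{FG} E. Fern\'andez-Cara and S. Guerrero, Global Carleman inequalities for parabolic systems and applications to controllability, SIAM J. Control Optim. 45 (2006).

\bibitem[FGIP]{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov and J.-P. Puel, Local exact controllability of the Navier--Stokes system, J. Math. Pures Appl. 83 (2004).

\bibitem[FI]{FI} A. V. Fursikov and O. Yu. Imanuvilov, Controllability of evolution equations, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem[G]{G} Y. Giga, Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces, Math. Z. 178 (1981).

\bibitem[GLMO]{GLMO} A. W. Green, K. Le Balc'h, J. Martin and M.-A. Orsoni, On the dimension of observable sets for the heat equation, preprint, 2024.

\bibitem[HHL]{HHL} Q. Han, R. Hardt and F.-H. Lin, Singular sets of higher order elliptic equations, Comm. Partial Differential Equations 28 (2003).

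\bibitem[I]{I} O. Yu. Imanuvilov, Remarks on exact controllability for the Navier--Stokes equations, ESAIM Control Optim. Calc. Var. 6 (2001).

\bibitem[IY]{IY} O. Yu. Imanuvilov and M. Yamamoto, Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations, Publ. Res. Inst. Math. Sci. 39 (2003).

\bibitem[LBM]{LBM} K. Le Balc'h and J. Martin, Quantitative propagation of smallness and spectral estimates for the Schr\"odinger operator, preprint, 2024.

\bibitem[LW]{LW} C.-L. Lin and J.-N. Wang, Quantitative uniqueness estimates for the generalized non-stationary Stokes system, Appl. Anal. 101 (2022).

\bibitem[Lo]{Lo} A. Logunov, Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure, Ann. of Math. 187 (2018).

\bibitem[LM]{LM} A. Logunov and E. Malinnikova, Quantitative propagation of smallness for solutions of elliptic equations, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

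\bibitem[Ma]{Ma} P. Mattila, Geometry of sets and measures in Euclidean spaces, Cambridge University Press, 1995.

\bibitem[Mi]{Mi} L. Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, Discrete Contin. Dyn. Syst. Ser. B 14 (2010).

\bibitem[PW]{PW} K. D. Phung and G. Wang, An observability estimate for parabolic equations from a measurable set in time and its applications, J. Eur. Math. Soc. 15 (2013).

\bibitem[Z]{Z} J. Zhu, Doubling inequality and nodal sets for solutions of bi-Laplace equations, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem[Z2]{Z2} J. Zhu, Upper bounds of nodal sets for solutions of bi-Laplace equations: II, arXiv:2603.04677.

\end{thebibliography}
\end{document}
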